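\documentclass[english,12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{a4wide,babel,mathtools,amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{The $G$-closure of Transport Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
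\maketitle

\begin{abstract}\textbf{Abstract}
We determine all equations that arise by homogenisation from transport equations $m\partial_tu+b\cdot\nabla u+au=f$ in $\R^d$, $d\geq3$, with bounded, time-independent coefficients and $\dive b=0$. The oscillations are arbitrary. The $G$-limits are exactly the averages along stationary generalised incompressible flows. Pointwise convex constraints on the coefficients are respected without loss, and prescribing their Young measure imposes Jensen's inequality and nothing else. In particular, the linear Boltzmann equation is a $G$-limit of steady transport equations. In the plane a further constraint appears, which is the only one if stagnation is excluded.
\end{abstract}
\noindent\textbf{MSC2020} Primary 35B27, Secondary 35Q49, 37C10, 76M50

\tableofcontents

\section{Introduction}

Evolutionary equations in the sense of Picard \cite{Pic09,STW22} have the form $(\partial_tM(\partial_t)+A)u=f$, with a skew-selfadjoint operator $A$ and a material law $M$. A sequence of them $G$-converges if the solution operators converge in the weak operator topology. Burazin, Erceg and Waurick \cite{BEW24} proved that, for fixed $A$, locally bounded sequences of uniformly well-posed material laws have $G$-convergent subsequences. Their theorem needs no compactness of the resolvent of $A$, and so it reaches transport equations, their main application. It does not say which limits occur, and it does not allow $A$ to oscillate.

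We address both points for the transport equation
\begin{equation}\label{eq:transport}
 m(x)\partial_tu+b(x)\cdot\nabla u+a(x)u=f\quad\text{on }\R\times\R^d,\qquad\dive b=0.
\end{equation}
Here $M(z)=m+a/z$ and $A=b\cdot\nabla$. Throughout, $\rho>\nu>0$ and $\alpha>0$ are fixed, and $K\subseteq\R^d\times\R\times\R$ is a compact convex set of triples $c=(b,m,a)$ such that
\begin{equation}\label{eq:K}
 m\geq0\text{ and }\nu m+a\geq\alpha\text{ on }K,\qquad\{b;\,(b,m,a)\in K\}\text{ has an interior point}.
\end{equation}
The basic example is $|b|\leq1$, $m=1$, $a=0$. A \textbf{coefficient field} is a smooth map $c=(b,m,a)\colon\R^d\to K$ with $\dive b=0$ (for rough fields see Remark \ref{rem:rough}). We write $\cS_c\colon f\mapsto u$ for the solution operator of \eqref{eq:transport} on the weighted space $L_{2,\rho}(\R;L_2(\R^d))$. The weak operator limit of a sequence $(\cS_{c_n})_n$ is its \textbf{$G$-limit}, and the set of all $G$-limits is the \textbf{$G$-closure}.

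The $G$-closure is not contained in the class of transport equations, nor in the class of \cite{BEW24}. For instance, fine layers moving with the velocities $\pm e_1$ lead to the operator $\partial_t-\partial_t^{-1}\partial_{x_1}^2$. The question of what class has to replace \eqref{eq:transport} goes back to Tartar, see \cite{Tar89} and \cite[Chapter 24]{Tar09}.

\begin{problem}\label{prob:main}
Determine the $G$-closure of \eqref{eq:transport}. Which of its elements can be reached by mixing given values of the coefficients in given proportions?
\end{problem}

The earlier results known to us concern oscillations with additional structure. Tartar \cite{Tar89} and Amirat, Hamdache and Ziani \cite{AHZ89} computed nonlocal effective equations when the direction of transport is fixed. Periodic and locally periodic fields were treated by Brenier \cite{Bre91}, Hou and Xin \cite{HX92}, E \cite{E92} and Tassa \cite{Tas97}. Briane \cite{Bri20} gave conditions without periodicity under which the limit is again a transport equation. For $d\geq3$ he requires a multiple of $b$ to be a cross product of gradients. Complete closure theorems exist for other equations, notably that of Camar-Eddine and Seppecher \cite{CS02} for diffusion with unbounded contrast.

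We solve Problem \ref{prob:main} for $d\geq3$. A \textbf{history} is a pair $\omega=(x,\kappa)$ of a point $x\in\R^d$ and a measurable map $s\mapsto\kappa_s\in K$ on $\R$. It records the present position of a particle and the coefficients that the particle meets. Its path and its shifts are
\[
 X_s(\omega)\coloneqq x+\int_0^sb(\kappa_r)\dd r,\qquad\vartheta_s\omega\coloneqq(X_s(\omega),\kappa_{s+\cdot}),
\]
where $b,m,a$ also denote the coordinate functions on $K$. A \textbf{stationary flow} is a measure $\eta$ on histories which is invariant under all $\vartheta_s$ and whose $x$-marginal is Lebesgue measure. Thus $\eta=\int\eta_x\dd x$ with probability measures $\eta_x$. These are the shift-invariant versions of Brenier's generalised incompressible flows \cite{Bre89}; paths may cross and branch. Averaging the formula of characteristics gives the operator
\begin{equation}\label{eq:Seta}
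 \cS_\eta f(t,x)\coloneqq\iint_0^\infty\e^{-\int_{-s}^0a(\kappa_r)\dd r}f\Big(t-\int_{-s}^0m(\kappa_r)\dd r,\,X_{-s}\Big)\dd s\dd\eta_x .
\end{equation}

\begin{thm}\label{thm:intro1}
Let $d\geq3$. Every sequence of coefficient fields has a $G$-convergent subsequence, and the $G$-closure of \eqref{eq:transport} equals
\[
 \{\cS_\eta;\ \eta\text{ a stationary flow}\}.
\]
\end{thm}

Proportions are described by Young measures. A sequence $(c_n)_n$ \textbf{generates} a measurable family $\lambda=(\lambda_x)_{x\in\R^d}$ of probability measures on $K$ if $\Phi(c_n)\to\int\Phi\dd\lambda_x$ weakly-$*$ in $L_\infty(\R^d)$ for all $\Phi\in C(K)$. Let $\mathsf c(\omega)$ denote the coefficient met at time $0$.

\begin{thm}\label{thm:intro2}
Let $d\geq3$. For an operator $\cS$ and a family $\lambda$ as above, the following are equivalent:
\begin{enumerate}
\item[(i)] $\cS$ is the $G$-limit of a sequence of coefficient fields generating $\lambda$.
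\item[(ii)] $\cS=\cS_\eta$ for a stationary flow $\eta$ such that $\int\Phi(\mathsf c)\dd\eta_x\leq\int\Phi\dd\lambda_x$ for all convex $\Phi\in C(K)$ and almost all $x$.
\end{enumerate}
\end{thm}

The operator $\cS_\eta$ comes from a transport equation without memory on the space of histories, see \eqref{eq:eff}. So every effective equation is a transport equation with hidden variables, and every such equation is an effective one. In particular, the $G$-closure is convex. For $m=1$ and $a=0$, its translation-invariant elements describe particles whose velocity is an \emph{arbitrary} stationary process with admissible values. The restriction on $d$ is sharp: Theorem \ref{thm:intro1} is false for $d=2$, and Theorem \ref{thm:plane} gives the planar $G$-closure when $b\neq0$ on $K$.

That all $G$-limits have the form \eqref{eq:Seta} is a compactness argument of the kind used in \cite{Bre89}. The substance of both theorems is the converse. The closest earlier result is Shnirelman's theorem \cite{Shn94}, see also \cite[Section 5]{AF09}. For $d\geq3$ it approximates generalised flows on a finite time interval, together with their action, by flows of \emph{time-dependent} fields. Here one \emph{steady} field has to reproduce the statistics of all trajectories. Its streamlines have to fill space without meeting, and no excess speed is available for them to avoid each other, since $\eta$ may use only boundary values of $K$. We insert one closed flow tube at a time into a fluid of variable density. The tube is sliced into sheets tangent both to its own velocity and to that of the fluid already present, so that the two pass through each other with almost unchanged velocities.

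Section \ref{sec:prl} sets up the framework and proves compactness. Section \ref{sec:main} contains the construction and the proofs of both theorems. Section \ref{sec:app} treats homogeneous limits and the plane, and Section \ref{sec:concl} states what remains open.

\section{Preliminaries -- Evolutionary Equations and Stationary Flows}\label{sec:prl}

For a Hilbert space $H$, let $L_{2,\rho}(\R;H)$ be the $L_2$-space for the measure $\e^{-2\rho t}\dd t$. The unitary Fourier--Laplace transformation turns $\partial_t$ into multiplication by $z\in\rho+\ii\R$. If $N$ is bounded, holomorphic and $L(H)$-valued on $\{\Re z>\nu\}$, then $N(\partial_t)$ denotes the operator corresponding to multiplication by $N(z)$. We need a special case of Picard's theorem.

\begin{thm}[{\cite[Theorem 6.2.1 and its proof]{STW22}}]\label{thm:picard}
Let $A$ be skew-selfadjoint in $H$, and let $m,a\in L(H)$ be selfadjoint with $m\geq0$ and $\nu m+a\geq\alpha$. Then the closure of $\partial_tm+a+A$ has the inverse $N(\partial_t)$, where $N(z)=(zm+a+A)^{-1}$ and $\|N(z)\|\leq1/\alpha$.
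\end{thm}

For a coefficient field, the flow $(\phi_s)_s$ of $b$ preserves Lebesgue measure. We realise $b\cdot\nabla$ as the generator of the unitary group $f\mapsto f\circ\phi_s$, and Theorem \ref{thm:picard} defines $\cS_c$.

\begin{rem}\label{rem:rough}
One may admit all measurable $c\colon\R^d\to K$ with $\dive b=0$ for which $b\cdot\nabla$ is essentially skew-selfadjoint on $C_c^\infty(\R^d)$. This changes neither Theorem \ref{thm:intro1} nor Theorem \ref{thm:intro2}. Indeed, the mollifications of $c$ are coefficient fields and converge almost everywhere. The operators $zm+a+b\cdot\nabla$ then converge on a core, so their uniformly bounded inverses converge strongly.
\end{rem}

By \eqref{eq:K} we can complete $b$ to affine coordinates $c=(b,q)$ on the affine hull of $K$. We use these from now on. Then $K$ has non-empty interior $K^\circ$, and $m,a$ are affine functions of $c$.

To obtain compactness we allow $\kappa_s$ to be a probability measure on $K$. Let $\cY$ be the set of these measurable maps $\kappa$, modulo null sets, with the topology generated by the functionals $\kappa\mapsto\iint\varphi(s,c)\dd\kappa_s(c)\dd s$, $\varphi\in C_c(\R\times K)$. We call $\kappa$ \textbf{ordinary} if it consists of Dirac measures. The space $\cY$ is compact and metrisable, and the ordinary elements are dense \cite[Chapter IV]{War72}. Put $\Omega\coloneqq\R^d\times\cY$. In the definition of $X_s$ and in \eqref{eq:Seta}, $\kappa_r$ is now to be read as its barycentre $\bar\kappa_r$. Then $\vartheta$ is a continuous flow on $\Omega$. We often use the following consequence of uniform continuity: for $F\in C_c(\Omega)$ and ordinary histories,
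\begin{equation}\label{eq:close}
 x_n-\tilde x_n\to0,\quad\kappa^n-\tilde\kappa^n\to0\text{ in }L_{1,\mathrm{loc}}\quad\Longrightarrow\quad F(x_n,\kappa^n)-F(\tilde x_n,\tilde\kappa^n)\to0 .
\end{equation}

Let $\cF(K)$ be the set of $\vartheta$-invariant Borel measures on $\Omega$ whose $x$-marginal is Lebesgue measure, with the topology of convergence against $C_c(\Omega)$. Let $\eta\in\cF(K)$. By Lebesgue's differentiation theorem, Fubini's theorem and invariance, $\kappa_0\coloneqq\lim_{\tau\downarrow0}\frac1\tau\int_0^\tau\kappa_s\dd s$ exists $\eta$-almost everywhere. We write $\mathsf c$ for its barycentre and $\mathsf b,\mathsf m,\mathsf a$ for the values of $b,m,a$ at $\mathsf c$. Replacing $\kappa$ by $\bar\kappa$ changes neither $\cS_\eta$ nor $\mathsf c$. Hence the theorems of the introduction mean the same for both notions of history.

Let $D$ be the generator of the unitary group $F\mapsto F\circ\vartheta_s$ on $L_2(\eta)$, and let $J\colon L_2(\R^d)\to L_2(\eta)$ be the isometry $Jf(x,\kappa)\coloneqq f(x)$. Theorem \ref{thm:picard} applies to the \textbf{effective equation}
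\begin{equation}\label{eq:eff}
 (\partial_t\mathsf m+\mathsf a+D)U=Jf,\qquad u=J^*U=\int U\dd\eta_x .
\end{equation}
It gives $u=N_\eta(\partial_t)f$ with $N_\eta(z)=J^*(z\mathsf m+\mathsf a+D)^{-1}J$. Integrating the weighted shift semigroup generated by $-(z\mathsf m+\mathsf a+D)$, we find for $f,g\in C_c(\R^d)$
\begin{equation}\label{eq:N}
 \langle g,N_\eta(z)f\rangle=\int_\Omega\overline{g(x)}\int_0^\infty\e^{-\int_{-s}^0(zm+a)(\bar\kappa_r)\dd r}f(X_{-s})\dd s\dd\eta .
\end{equation}
As $\e^{-z\tau}$ corresponds to a delay by $\tau$, this says that $N_\eta(\partial_t)=\cS_\eta$.

For a coefficient field $c$ put $\omega_c(x)\coloneqq(x,(c(\phi_sx))_s)$, and let $\eta[c]$ be the image of Lebesgue measure under $\omega_c$. Since $\omega_c\circ\phi_s=\vartheta_s\circ\omega_c$, we have $\eta[c]\in\cF(K)$. In this case $J$ is unitary and turns \eqref{eq:transport} into \eqref{eq:eff}, so $\cS_{\eta[c]}=\cS_c$.

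\begin{prop}\label{prop:comp}
The set $\cF(K)$ is convex, compact and metrisable. The map $\eta\mapsto\cS_\eta$ is continuous into the weak operator topology. For $F\in C_c(\Omega)$ and $\Phi\in C(K)$, the map $\eta\mapsto\int F\,\langle\kappa_0,\Phi\rangle\dd\eta$ is continuous.
\end{prop}
\begin{proof}
The measures in $\cF(K)$ are uniformly bounded on compact sets. Both defining conditions are affine and can be tested with functions in $C_c(\Omega)$. This proves the first claim. The integrand over $\Omega$ in \eqref{eq:N} belongs to $C_c(\Omega)$, and $\|N_\eta(z)\|\leq1/\alpha$. So $N_\eta(z)$ is weakly continuous in $\eta$, and dominated convergence in $z$ gives the second claim. Finally, put $F_\tau\coloneqq\frac1\tau\int_0^\tau F\circ\vartheta_{-s}\dd s$. By invariance,
\[
 \int F_\tau\,\langle\kappa_0,\Phi\rangle\dd\eta=\int F\,\frac1\tau\int_0^\tau\langle\kappa_s,\Phi\rangle\dd s\dd\eta ,
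\]
which is continuous in $\eta$. As $\tau\to0$, we have $F_\tau\to F$ uniformly with supports in a fixed compact set. Hence the left-hand side converges uniformly on $\cF(K)$.
\end{proof}

In particular, if $\eta[c_n]\to\eta$, then $(c_n)_n$ has the $G$-limit $\cS_\eta$ and generates
\begin{equation}\label{eq:young}
 \lambda_x=\int\kappa_0\dd\eta_x .
\end{equation}

\section{A $G$-closure Theorem for Transport Equations}\label{sec:Gclosure}\label{sec:main}

In this section $d\geq3$. Both theorems of the introduction follow from a density statement.

\begin{thm}\label{thm:dense}
The measures $\eta[c]$, with $c$ a coefficient field, are dense in $\cF(K)$.
\end{thm}

\begin{rem}
The proof borrows several ideas. Smoothing finitely many trajectories is part of Shnirelman's argument \cite{Shn94}. Approximating invariant measures by closed orbits is classical in ergodic theory, see \cite{Sig72}. Lamination and Vitali coverings are standard in the theory of composites, see \cite{Tar09}. The new step is the insertion of a tube into a steady flow, Lemma \ref{lem:lam} and Proposition \ref{prop:insert}.
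\end{rem}

We first work on a torus $\T=\R^d/L\Z^d$, with the compact space of histories $\Omega_\T\coloneqq\T\times\cY$. Fix an open convex set $O\neq\emptyset$ with $\overline O\subseteq K^\circ$, and a point $c_0=(b_0,q_0)\in O$.

A \textbf{stream} is a pair $(\mu,c)$ of smooth maps $\mu\colon\T\to[0,\infty)$ and $c=(b,q)\colon\T\to O$ with $\dive(\mu b)=0$. It is \textbf{positive} if $\mu>0$. The flow of $b$ preserves $\mu\dd x$, and we let $\eta[\mu,c]$ be the image of $\mu\dd x$ under $\omega_c$. Only the values of $c$ on $\spt\mu$ matter. It is enough to specify $c$ near this set, as it can be joined to $c_0$ by a cut-off. The \textbf{blend} of finitely many streams $(\mu_i,c_i)$, one of them positive, is the positive stream
\[
 \Big(\sum\nolimits_i\mu_i,\ \sum\nolimits_i\mu_ic_i\Big/\sum\nolimits_i\mu_i\Big).
\]
In general its measure is far from $\sum_i\eta[\mu_i,c_i]$, because blending averages the velocities.

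For finite measures on $\Omega_\T$ whose $x$-marginals have continuous densities, we write $\eta_n\rightrightarrows\eta$ if $\eta_n\to\eta$ weakly and the densities converge uniformly. This convergence is metrisable. Let $\cA$ be the $\rightrightarrows$-closure of the set of measures of positive streams.

The first lemma identifies the limit of a portion of fluid that exchanges little mass with the rest.

\begin{lem}\label{lem:ident}
Let $(\mu_n,c_n)$ and $(\mu,c)$ be streams and $\chi_n\in C^\infty(\T;[0,1])$. Assume
\[
 \int|\chi_n\mu_n-\mu|\to0,\qquad\int\chi_n\mu_n|c_n-c|\to0,\qquad\int\mu_n|b_n\cdot\nabla\chi_n|\to0 .
\]
Then $\chi_n(x)\,\eta[\mu_n,c_n]\to\eta[\mu,c]$ weakly.
\end{lem}
\begin{proof}
Let $\phi^n$ be the flow of $b_n$, let $T>0$ and put $e_n(x)\coloneqq\int_{-T}^T|c_n-c|(\phi^n_sx)\dd s$. Invariance of $\mu_n\dd x$ gives $\int|\chi_n\circ\phi^n_{-s}-\chi_n|\mu_n\leq|s|\int\mu_n|b_n\cdot\nabla\chi_n|$, and therefore
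\[
 \int e_n\chi_n\mu_n\leq2T\int\chi_n\mu_n|c_n-c|+T^2\operatorname{diam}(K)\int\mu_n|b_n\cdot\nabla\chi_n|\to0 .
\]
By Gronwall's inequality, $\int_{-T}^T|c_n(\phi^n_sx)-c(\phi_sx)|\dd s\leq Ce_n(x)$, where $C$ depends only on $T$ and the Lipschitz constant of $c$. As $T$ is arbitrary, \eqref{eq:close} yields $\int|F\circ\omega_{c_n}-F\circ\omega_c|\chi_n\mu_n\to0$ for $F\in C(\Omega_\T)$. The claim follows from $\chi_n\mu_n\to\mu$ in $L_1$.
\end{proof}

Two streams with a common first integral can be superposed.

\begin{lem}\label{lem:lam}
Let $(\mu,c)$ be a positive stream and $(\sigma,c')$ a stream. Let $U\supseteq\spt\sigma$ be open, and let $h\in C^\infty(U;\R)$ satisfy $\nabla h\neq0$ and $b\cdot\nabla h=b'\cdot\nabla h=0$ on $U$. Then $\eta[\mu,c]+\eta[\sigma,c']\in\cA$.
\end{lem}
\begin{proof}
Fix $\zeta\in C_c^\infty(U;[0,1])$ with $\zeta=1$ near $\spt\sigma$. For $\delta>0$ choose smooth $1$-periodic functions $g\geq0$ and $0\leq\hat g\leq1$ with $\int_0^1g=1$, $\hat g=1$ on $\spt g$ and $\int_0^1\hat g\leq\delta$. Write $g_\eps\coloneqq g(h/\eps)$ and $\hat g_\eps\coloneqq\hat g(h/\eps)$. We let $\delta\to0$, always taking $\eps$ sufficiently small in dependence on $\delta$.

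\emph{Step 1: concentrating the second stream on thin sheets.} Since $b'\cdot\nabla h=0$, the pair $(g_\eps\sigma,c')$ is a stream. Let $(\mu_\eps,c_\eps)$ be its blend with $(\mu,c)$, and let $\chi\coloneqq\zeta\hat g_\eps$. As $\chi=1$ on $\spt(g_\eps\sigma)$, we have
\begin{gather*}
 \chi\mu_\eps=\chi\mu+g_\eps\sigma,\qquad(1-\chi)\mu_\eps=(1-\chi)\mu,\qquad\mu_\eps b_\eps\cdot\nabla\chi=\hat g_\eps\,\mu\,b\cdot\nabla\zeta,\\
 \chi\mu_\eps|c_\eps-c'|=\chi\mu|c-c'|,\qquad(1-\chi)\mu_\eps|c_\eps-c|=0 .
\end{gather*}
Locally $h$ is a coordinate, so $g_\eps\to1$ and $\hat g_\eps\to\int_0^1\hat g$ weakly-$*$ in $L_\infty(U)$ as $\eps\to0$. Thus we can arrange that $\int\hat g_\eps(\zeta+|\nabla\zeta|)\to0$ and that $\chi\mu_\eps\to\sigma$ weakly as measures. The proof of Lemma \ref{lem:ident} uses its first hypothesis only to bound the masses and to integrate the continuous function $F\circ\omega_c$, so weak convergence suffices there. Applying the lemma to $\chi$ and to $1-\chi$ gives
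\begin{equation}\label{eq:split}
 \eta[\mu_\eps,c_\eps]\to\eta[\mu,c]+\eta[\sigma,c']\quad\text{weakly}.
\end{equation}

\emph{Step 2: inflating the sheets.} The density $\mu_\eps$ oscillates, and we flatten it by a change of variables. Let $G$ be a periodic primitive of $g-1$, and put
\[
 \theta\coloneqq\frac{\sigma}{\mu+\sigma},\qquad\Gamma(x)\coloneqq x+\eps\,G(h/\eps)\,\theta\,\frac{\nabla h}{|\nabla h|^2},
\]
with $\Gamma(x)=x$ outside $U$. For fixed $\delta$, uniformly on $\T$,
\[
 \Gamma'=I+\theta(g_\eps-1)\frac{\nabla h\otimes\nabla h}{|\nabla h|^2}+O(\eps).
\]
Since $b_\eps\cdot\nabla h=0$ on $U$ and $1+\theta(g_\eps-1)=\mu_\eps/(\mu+\sigma)$, it follows that
\begin{equation}\label{eq:Gamma}
 \Gamma'b_\eps=b_\eps+O(\eps),\qquad\det\Gamma'=\frac{\mu_\eps}{\mu+\sigma}+O(\eps).
\end{equation}
As $\mu_\eps\geq\mu>0$, the map $\Gamma$ is a local diffeomorphism of $\T$ for small $\eps$, hence a covering. It is homotopic to the identity, so it is a diffeomorphism. Define $(\tilde\mu,\tilde c)$ by
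\[
 \tilde\mu\circ\Gamma\coloneqq\mu_\eps/\det\Gamma',\qquad\tilde c\circ\Gamma\coloneqq(\Gamma'b_\eps,q_\eps).
\]
Then $\Gamma$ maps $\mu_\eps\dd x$ to $\tilde\mu\dd x$ and conjugates the two flows, so $\dive(\tilde\mu\tilde b)=0$. By \eqref{eq:Gamma}, $\tilde\mu=\mu+\sigma+O(\eps)$ and $\tilde c\circ\Gamma=c_\eps+O(\eps)$. The values of $c_\eps$ lie in the convex hull of $c(\T)\cup c'(\T)$, a compact subset of $O$. Hence $(\tilde\mu,\tilde c)$ is a positive stream. The histories $\omega_{\tilde c}(\Gamma x)$ and $\omega_{c_\eps}(x)$ differ by $O(\eps)$ uniformly. So \eqref{eq:close} and \eqref{eq:split} give $\eta[\tilde\mu,\tilde c]\rightrightarrows\eta[\mu,c]+\eta[\sigma,c']$.
\end{proof}

A stream $(\sigma,c')$ is a \textbf{tube} if there are $\ell>0$, an open ball $B\subseteq\R^{d-1}$, a diffeomorphism $\Psi$ of $(\R/\ell\Z)\times B$ onto an open subset of $\T$ and a weight $0\leq w\in C_c^\infty(B)$ such that, in the coordinates $(s,y)$ given by $\Psi$,
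\[
 \sigma\dd x=w(y)\dd s\dd y,\qquad b'=\partial/\partial s\quad\text{where }w>0,
\]
and $\sigma=0$ off the range of $\Psi$. These identities imply $\dive(\sigma b')=0$, whatever the weight.

Two vector fields do not usually have a common first integral. The next proof creates one by splitting a tube into thin strands and twisting each of them.

\begin{prop}\label{prop:insert}
If $\eta\in\cA$ and $(\sigma,c')$ is a tube, then $\eta+\eta[\sigma,c']\in\cA$.
\end{prop}
\begin{proof}
As $\cA$ is closed, we may assume $\eta=\eta[\mu,c]$ with a positive stream $(\mu,c)$.

\emph{Step 1: general position.} Call $y\in B$ \emph{good} if $b$ is nowhere a multiple of $\partial_s\Psi$ on the loop $\Psi(\cdot,y)$. For small $e\in\R^d$, replacing $b$ by $b+e/\mu$ gives another positive stream, and by Lemma \ref{lem:ident} its measure tends to $\eta$ as $e\to0$. A fixed $y$ fails to be good for this stream only if $e$ lies in the range of the smooth map
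\[
 (s,t)\mapsto\mu(\Psi(s,y))\big(t\,\partial_s\Psi(s,y)-b(\Psi(s,y))\big).
\]
This range is a null set because $d\geq3$. The set of exceptional pairs $(e,y)$ is $\sigma$-compact. By Fubini's theorem we may therefore assume that almost every $y$ is good.

\emph{Step 2: adapted coordinates.} Let $y_0$ be good with $w(y_0)>0$. The $y$-component $b^\perp(s)$ of $b$ at $(s,y_0)$ does not vanish. Since $SO(d-2)$ is connected, there is a smooth $\ell$-periodic $R(s)\in SO(d-1)$ with first column $b^\perp/|b^\perp|$. Put $\hat y\coloneqq R(s)^\top(y-y_0)$. On the loop $\{y=y_0\}$ we have $b\cdot\nabla\hat y_1\neq0$ and $b\cdot\nabla\hat y_2=0$. Hence the non-characteristic problem
\[
 b\cdot\nabla h=0,\qquad h=\hat y_2\ \text{ on }\{\hat y_1=0\}
\]
has a smooth solution near this compact loop. On the loop $h=0$, and the differentials of $h$ and $\hat y_2$ coincide there, since they agree on $b$ and on vectors tangent to $\{\hat y_1=0\}$.

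Let $v$ be $\hat y$ with its second entry replaced by $h$. Then $(s,v)$ are coordinates near the loop, which is $\{v=0\}$. Let $\tilde b$ be the field $\partial/\partial s$ of these new coordinates, and let $\tilde c\coloneqq(\tilde b,q')$. We have $b\cdot\nabla h=\tilde b\cdot\nabla h=0$ and $\nabla h\neq0$. Moreover, for $|y-y_0|\leq r$,
\begin{equation}\label{eq:coord}
 |v|=|y-y_0|+O(r^2),\qquad\det(\partial v/\partial y)=1+O(r),\qquad\tilde c=c'+O(r).
\end{equation}

\emph{Step 3: replacing the tube by adapted strands.} Let $0<\delta<1/5$. Choose smooth $\zeta_1,\zeta_2\colon[0,\infty)\to[0,1]$ with
\[
 \zeta_1=1\text{ on }[0,1-2\delta],\quad\spt\zeta_1\subseteq[0,1-\delta],\qquad\zeta_2=1\text{ on }[0,1-5\delta],\quad\spt\zeta_2\subseteq[0,1-4\delta].
\]
For $y_0$ as in Step 2 and small $r$, let $Z\coloneqq\{|y-y_0|\leq r\}$ and $U\coloneqq\{|v|<(1-3\delta)r\}$, both regarded as subsets of $\T$. For $j=1,2$ define densities by
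\[
 \sigma_j\dd x\coloneqq w(y)\,\zeta_j(|y-y_0|/r)\dd s\dd y,\qquad\tilde\sigma_j\dd x\coloneqq w(y_0)\,\zeta_j(|v|/r)\dd s\dd v .
\]
By \eqref{eq:coord}, the following holds for all $r$ below a threshold depending on $y_0$ and $\delta$. The set $Z$ lies in $\{\sigma>0\}$ and in the domain of the new coordinates, it contains $U$ and $\spt\tilde\sigma_j$, we have $\tilde c(Z)\subseteq O$, and
\begin{equation}\label{eq:strand}
 |\tilde\sigma_j-\sigma_j|\leq\delta\ \text{ and }\ |\tilde c-c'|\leq\delta\ \text{ on }Z,\qquad\sigma_1=\sigma\ \text{ on }U .
\end{equation}
By Vitali's covering theorem, finitely many disjoint closed balls $\overline B(y_0,r)$ of this kind cover $\{w>0\}$ up to measure $\delta$. The corresponding sets $Z$ are disjoint and compact. From now on $\sigma_j$ and $\tilde\sigma_j$ denote the sums over these balls, $U$ denotes the union, and $h$ and $\tilde c$ are defined piece by piece. Then \eqref{eq:strand} still holds, and $\|\sigma-\sigma_2\|_{L_1}=O(\delta)$.

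Let $(\hat\mu,\hat c)$ be the blend of the three streams
\[
 (\mu,c),\qquad(\sigma-\sigma_1,c'),\qquad(\tilde\sigma_1-\tilde\sigma_2,\tilde c).
\]
The second density vanishes on $U$. So $\hat b$ is a convex combination of $b$ and $\tilde b$ there, and $\hat b\cdot\nabla h=0$ on $U$. Since $\spt\tilde\sigma_2\subseteq U$, Lemma \ref{lem:lam} gives
\[
 \eta[\hat\mu,\hat c]+\eta[\tilde\sigma_2,\tilde c]\in\cA .
\]
Now let $\delta\to0$. The density $\hat\mu+\tilde\sigma_2=\mu+\sigma+\tilde\sigma_1-\sigma_1$ tends to $\mu+\sigma$ uniformly. Also $\tilde\sigma_2\to\sigma$ in $L_1$, and hence $\hat\mu\to\mu$ in $L_1$. Finally, $\hat\mu|\hat c-c|\leq\operatorname{diam}(K)(\hat\mu-\mu)$ and $\tilde\sigma_2|\tilde c-c'|\leq\delta\tilde\sigma_2$. Lemma \ref{lem:ident} with $\chi_n=1$ shows that the two summands converge to $\eta[\mu,c]$ and $\eta[\sigma,c']$.
\end{proof}

Next we show that there are enough tubes. A measure on histories \textbf{has values in} $K'$ if it is carried by histories with $\spt\kappa_s\subseteq K'$ for almost all $s$.

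\begin{lem}\label{lem:loops}
Every finite $\vartheta$-invariant measure $\eta$ on $\Omega_\T$ with values in a compact set $K'\subseteq O$ is a weak limit of finite sums of measures of tubes.
\end{lem}
\begin{proof}
These sums form a convex cone. By the Hahn--Banach theorem it suffices to prove $\int F\dd\eta\geq0$ for every real $F\in C(\Omega_\T)$ whose integral against every tube is non-negative. We claim that
\begin{equation}\label{eq:loop}
 \int_0^\ell F(\vartheta_s\omega)\dd s\geq0
\end{equation}
for each ordinary history $\omega$ with $\vartheta_\ell\omega=\omega$ and values in a compact subset of $O$. Mollifying $\kappa$ preserves its integral over a period, so we may assume $\kappa$ smooth. As $d\geq3$, smooth embeddings of a circle in $\T$ are $C^1$-dense \cite[Chapter 2]{Hir76}, so we may assume that $X\colon\R/\ell\Z\to\T$ is one. Its normal bundle is orientable, hence trivial. Thus there is a tubular neighbourhood $\Psi$ with $\Psi(s,0)=X_s$. For small $y$ put $c'(\Psi(s,y))\coloneqq(\partial_s\Psi(s,y),q(\kappa_s))\in O$. Letting the weight $w$ tend to the Dirac measure at $0$ proves \eqref{eq:loop}.

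Choose $r>0$ with $\overline B(b_0,r)\times\{q_0\}\subseteq O$, and let $T_0\coloneqq\sqrt dL/r$. Any two points of $\T$ are joined in time $T_0$ by a constant velocity in $\overline B(b_0,r)$. So the part over $[0,T]$ of an ordinary $K'$-valued history $\omega$ extends to a history of period $T+T_0$ to which \eqref{eq:loop} applies. By \eqref{eq:close},
\[
 \frac1T\int_0^TF(\vartheta_s\omega)\dd s\geq-\eps_T ,
\]
where $\eps_T$ does not depend on $\omega$ and tends to $0$ as $T\to\infty$. By density of the ordinary histories, this holds for all histories with values in $K'$. Integrate against $\eta$ and let $T\to\infty$.
\end{proof}

\begin{prop}\label{prop:torus}
Let $\eta$ be a $\vartheta$-invariant measure on $\Omega_\T$ with Lebesgue $x$-marginal and values in a compact subset of $K^\circ$. Then there are coefficient fields $\hat c_n$ on $\T$ with $\eta[\hat c_n]\to\eta$.
\end{prop}
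\begin{proof}
Choose $O$ to contain the compact subset, and let $\eta_n\to\eta$ be as in Lemma \ref{lem:loops}. Let $\varphi$ be a smooth probability density on $\T$, and let $\varphi*{}$ denote averaging over translations in $x$. Then $\varphi*\eta_n\rightrightarrows\varphi*\eta$. Translates of tubes are tubes, and $\eta_n$ has a smooth density. So Riemann sums exhibit $\varphi*\eta_n$ as a $\rightrightarrows$-limit of finite sums of measures of tubes.

For constant $\delta>0$ the stream $(\delta,c_0)$ is positive. Repeated use of Proposition \ref{prop:insert} and the closedness of $\cA$ give $\eta[\delta,c_0]+\varphi*\eta\in\cA$. This measure has density $1+\delta$. Letting $\delta\to0$ and $\varphi$ tend to the Dirac measure, we obtain $\eta\in\cA$.

Thus $\eta[\mu_n,c_n]\to\eta$ for positive streams with $\mu_n\to1$ uniformly. Put $\hat c_n\coloneqq(\mu_nb_n,q_n)$. As $\overline O\subseteq K^\circ$, this is a coefficient field for large $n$. Its trajectories are those of $b_n$, reparametrised at a rate tending to $1$ uniformly. Substituting this change of time in the functionals defining the topology of $\cY$ shows that the distance between $\omega_{\hat c_n}(x)$ and $\omega_{c_n}(x)$ tends to $0$ uniformly in $x$. Hence $\eta[\hat c_n]\to\eta$.
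\end{proof}

It remains to pass from $\R^d$ to large tori. We use the superposition principle \cite[Theorem 8.2.1]{AGS08}, which transfers to $\T$ by embedding it in a Euclidean space: a weakly continuous family of finite measures solving the continuity equation with a bounded Borel velocity is the family of time marginals of a measure on integral curves of that velocity.

\begin{lem}\label{lem:per}
The periodic extensions of the measures in Proposition \ref{prop:torus}, with $L>0$ arbitrary, are dense in $\cF(K)$.
\end{lem}
\begin{proof}
Let $\eta\in\cF(K)$. Fix $c_0=(b_0,q_0)$ and $r>0$ with $\overline B(b_0,r)\times\{q_0\}\subseteq K^\circ$. We use parameters $T\geq1$, $\delta\in(0,1)$, $\eps>0$ and $L$, chosen in this order. Constants $C$ depend only on $K$ and $d$.

\emph{Step 1: moving into the interior.} Replace each $\kappa_s$ by the image of $\kappa_{(1-\delta)s}$ under $c\mapsto(1-\delta)c+\delta c_0$, and let $\pi$ be the resulting image of $\eta$. It has values in a compact subset of $K^\circ$, and $\pi\to\eta$ against $C_c(\Omega)$ as $\delta\to0$. The new paths are $X_{(1-\delta)s}+\delta sb_0$. So the image of $\pi$ under each $X_s$ is Lebesgue measure.

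\emph{Step 2: cutting off.} Choose $\zeta\in C_c^\infty(\R^d;[0,1])$ with $\zeta=1$ on $B(0,1/\eps)$ and $(1+|x|)|\nabla\zeta|\leq\eps$. Let $\beta$, $\varrho$ and $j$ be the densities on $(0,T)\times\R^d$ of the images of
\[
 \dot X_s\dd s\dd\pi,\qquad\zeta(X_0)\dd s\dd\pi,\qquad\zeta(X_0)\dot X_s\dd s\dd\pi
\]
under $(s,\omega)\mapsto(s,X_s)$. They are bounded, $\varrho$ and $j$ have bounded support, and
\[
 \dive\beta=0,\qquad\partial_s\varrho+\dive j=0,\qquad0\leq\varrho\leq1,\qquad|\varrho-\zeta|+|j-\zeta\beta|\leq CT\eps .
\]
The last estimate holds because $|\zeta(X_0)-\zeta(X_s)|\leq CT\eps$. Put
\[
 V(s,x)\coloneqq\int_0^1t^{d-2}\big(\beta(s,tx)-b_0\big)\dd t,\qquad W_{ik}\coloneqq x_kV_i-x_iV_k .
\]
Then $\dive V=0$ and $\sum_k\partial_kW_{ik}=(d-1)V_i+x\cdot\nabla V_i=(\beta-b_0)_i$ in distributions, as one checks first for mollified $\beta$. Also $|W|\leq C|x|$. Hence $\tilde\beta_i\coloneqq\sum_k\partial_k(\zeta W_{ik})$ defines a divergence-free field of bounded support with $|\tilde\beta-\zeta(\beta-b_0)|\leq C\eps$. Set
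\[
 p\coloneqq1-(1-\delta)\varrho\geq\delta,\qquad v\coloneqq b_0+(1-\delta)\frac{\tilde\beta-j+\varrho b_0}{p}.
\]
Then $pv=b_0+(1-\delta)(\tilde\beta-j)$, so $\partial_sp+\dive(pv)=0$. Moreover, $|v-b_0|\leq CT\eps/\delta\leq r$ for small $\eps$.

Outside a bounded set we have $(p,v)=(1,b_0)$, so for large $L$ we may regard $p$ and $v$ as defined on $\T$. The superposition principle gives a measure $\pi'$ on curves $\gamma\colon[0,T]\to\T$ with marginals $p(s,\cdot)\dd x$ and $|\dot\gamma-b_0|\leq r$. We view these curves as segments of histories, with $\kappa=(\dot\gamma,q_0)$. Then
\[
 \hat\pi\coloneqq(1-\delta)\zeta(X_0)\pi+\pi'
\]
is a finite measure on segments over $[0,T]$ in $\T$. It has values in a compact subset of $K^\circ$, and its image under each $X_s$, $0\leq s\leq T$, is Lebesgue measure.

\emph{Step 3: restoring stationarity.} Form the two-sided stationary Markov chain of segments in which each segment is drawn from $\hat\pi$ conditioned to start where the previous one ends. This is possible because $X_0$ and $X_T$ have the same distribution. Concatenation gives a $\vartheta_T$-invariant measure $\Pi$ on $\Omega_\T$ whose part over $[0,T]$ is $\hat\pi$. The average $\eta'$ of its images under $\vartheta_s$, $s\in[0,T]$, satisfies the hypotheses of Proposition \ref{prop:torus}.

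To compare $\eta'$ with $\eta$ it suffices, by the Stone--Weierstrass theorem, to consider finitely many $F\in C_c(\Omega)$ depending only on $x$ and $\kappa|_{[-S,S]}$ for some $S$. Let them vanish for $|x|\geq R_0$, and put $C_F\coloneqq\|F\|_\infty|B(0,R_0)|$. For small $\eps$ and $s\in[0,T]$, $|X_s|\leq R_0$ implies $\zeta(X_0)=1$. In particular $p=\delta$ on $B(0,R_0)$. Hence, for large $L$,
\[
 \Big|\int F\circ\vartheta_s\dd\Pi-\int F\circ\vartheta_s\dd\pi\Big|\leq2\delta C_F\qquad(S\leq s\leq T-S).
\]
For all $s$, both integrals are bounded by $C_F$, and the second tends to $\int F\dd\eta$ as $\delta\to0$. Averaging over $s$, we obtain $|\int F\dd\eta'-\int F\dd\eta|\leq4C_FS/T+o(1)$ as $\delta\to0$. Taking $T$ large finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Weak convergence on a fixed torus implies convergence of the periodic extensions in $\cF(K)$. Combine Proposition \ref{prop:torus} with Lemma \ref{lem:per}.
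\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
For coefficient fields $c_n$, Proposition \ref{prop:comp} gives a subsequence with $\eta[c_n]\to\eta$, and hence $\cS_{c_n}\to\cS_\eta$. By Theorem \ref{thm:dense}, every $\eta\in\cF(K)$ arises in this way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
(i)$\Rightarrow$(ii): Pass to a subsequence with $\eta[c_n]\to\eta$. Then $\cS=\cS_\eta$, and the inequality follows from \eqref{eq:young} and $\Phi(\mathsf c)\leq\langle\kappa_0,\Phi\rangle$.

(ii)$\Rightarrow$(i): Let $\gamma_x$ be the law of $\mathsf c$ under $\eta_x$. For almost every $x$ it is dominated by $\lambda_x$ in the convex order. By Strassen's theorem \cite{Str65}, two measures so ordered are the marginals of a one-step martingale, and this coupling can be chosen measurably in a parameter \cite{LV17}. So there is a Borel family $P(x,c)$ of probability measures on $K$ such that $P(x,c)$ has barycentre $c$ and $\int P(x,c)\dd\gamma_x(c)=\lambda_x$ for almost all $x$. (On the exceptional null set of pairs $(x,c)$ we let $P(x,c)$ be the Dirac measure at $c$.)

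The map $(x,\kappa)\mapsto(x,(P(X_s,\bar\kappa_s))_s)$ preserves barycentres and commutes with $\vartheta$. The image $\eta'$ of $\eta$ therefore belongs to $\cF(K)$. It satisfies $\cS_{\eta'}=\cS_\eta$ and $\int\kappa_0\dd\eta'_x=\lambda_x$. Apply Theorem \ref{thm:dense} to $\eta'$ and use \eqref{eq:young}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection*{Spatially homogeneous limits}

Let $m=1$ and $a=0$, so that $K$ is a set of velocities.

\begin{cor}\label{cor:hom}
Let $d\geq3$. The $G$-limits commuting with all spatial translations are exactly the operators
\[
 \cS f(t,x)=\int_0^\infty\mathbb E\,f\Big(t-s,\,x-\int_{-s}^0V_r\dd r\Big)\dd s ,
\]
where $(V_s)_{s\in\R}$ is a measurable stationary process with values in $K$.
\end{cor}
\begin{proof}
The translation-invariant elements of $\cF(K)$ are the products $\dd x\otimes\mathbb P$ with $\mathbb P$ a shift-invariant probability measure on $\cY$. With $V=\bar\kappa$ they give exactly the stated operators, which are $G$-limits by Theorem \ref{thm:intro1}. Conversely, if a $G$-limit $\cS$ commutes with translations, then translations act on the non-empty compact convex set $\{\eta;\,\cS_\eta=\cS\}$. They have a common fixed point by the Markov--Kakutani theorem.
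\end{proof}

Here the hidden variables can be eliminated. Let $D_0$ generate the shift on $L_2(\mathbb P)$, let $Q$ be the projection onto the functions of mean zero, and put $\bar b\coloneqq\mathbb EV_0$. By \eqref{eq:N}, $N_\eta(z)$ is the Fourier multiplier $\langle1,(z+D_0+\ii\xi\cdot V_0)^{-1}1\rangle$. The Schur complement with respect to the constants yields the nonlocal equation
\[
 \partial_tu+\bar b\cdot\nabla u-\dive\mathcal K(\partial_t,-\ii\nabla)\nabla u=f,
\]
where $\mathcal K_{ik}(z,\xi)=\langle QV_0^i,(z+D_0+\ii Q(\xi\cdot V_0)Q)^{-1}QV_0^k\rangle$. The layered flows of \cite{AHZ89} correspond to processes that are constant in time and take values in a line.

\subsection*{The linear Boltzmann equation}

Let $K$ be the unit ball. Let $V$ be uniformly distributed on the unit sphere, and resample it independently at the times of a Poisson process of rate $\gamma\geq0$. Conditioning on $V_0=v$ and on the last jump shows that $u=\cS f$ is given by
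\begin{equation}\label{eq:boltz}
 \partial_tU+v\cdot\nabla_xU+\gamma(U-u)=f(t,x),\qquad u=\int_{|v|=1}U\dd v ,
\end{equation}
with the normalised surface measure. Thus, for $d\geq3$, there is one sequence of smooth, steady, divergence-free fields with $|b_n|\leq1$ such that, for every $f$, the solutions of $\partial_tu_n+b_n\cdot\nabla u_n=f$ converge weakly to the density $u$ in \eqref{eq:boltz}.

\subsection*{Transport in the plane}

We return to general $K$. For $\eta\in\cF(K)$ put $\mathsf R_\eta(x)\coloneqq\int\mathsf b\otimes\mathsf b\dd\eta_x$. For $d=2$, the condition $\det\mathsf R_\eta(x)=0$ says that the velocities at $x$ are almost surely collinear.

\begin{thm}\label{thm:plane}
Let $d=2$. Every $G$-limit equals $\cS_\eta$ for a stationary flow with $\det\mathsf R_\eta=0$ almost everywhere. If $b\neq0$ on $K$, then every such $\cS_\eta$ is a $G$-limit.
\end{thm}
\begin{proof}
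Let $\eta[c_n]\to\eta$. For real $F\in C_c(\Omega)$ put $j_F(x)\coloneqq\int F\mathsf b\dd\eta_x$. With $F_\tau$ from the proof of Proposition \ref{prop:comp}, the function $f_n\coloneqq F_\tau\circ\omega_{c_n}$ is Lipschitz along the flow of $b_n$, with constant $2\|F\|_\infty/\tau$. So $\dive(f_nb_n)$ is bounded in $L_\infty$, and $f_nb_n\to j_{F_\tau}$ weakly-$*$ by that proposition. By the div-curl lemma \cite{Mur78}, the determinant of two bounded sequences of planar fields with bounded divergences passes to weak-$*$ limits. Two multiples of $b_n$ have determinant zero, so $\det(j_{F_\tau},j_{G_\tau})=0$ for all real $F,G\in C_c(\Omega)$. Let $\tau\to0$, and then let $F\to\mathsf b_1$ and $G\to\mathsf b_2$ in $L_{2,\mathrm{loc}}(\eta)$. This gives $\det\mathsf R_\eta=0$.

For the converse we may assume that $\eta$ is carried by ordinary histories and, after a rotation, that $b_1>0$ on $K$. The projective image $K^*\coloneqq\{(1,b_2,q)/b_1;\,(b,q)\in K\}$ is compact and convex, with interior points. The \emph{profile} $k=(k_1,k_2,k_3)\colon\R\to K^*$ of a history assigns to $\xi$ the image of the coefficient met at abscissa $\xi$.

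By stationarity the mean velocity $\bar b=\int\mathsf b\dd\eta_x$ is divergence-free, say $\bar b=(\partial_2\psi,-\partial_1\psi)$. The equation $\psi(\xi,Y(\xi,p))=p$ defines a Lipschitz function $Y$. As $\mathsf b$ is parallel to $\bar b(x)$, almost every path runs along a graph $Y(\cdot,p)$. Each path crosses $\xi=0$ exactly once, so $\eta$ is the product of $\dd s$ and a measure on this cross-section. Since $\dd s=k_1\dd\xi$ and $\bar b_1\dd x=\dd\xi\dd p$, we can write
\[
 \eta=k_1(\xi)\dd\xi\dd Q_p(k)\dd p
\]
with probability measures $Q_p$ on $L_{1,\mathrm{loc}}(\R;K^*)$. For almost every $p$,
\begin{equation}\label{eq:pair}
 k_2=\partial_\xi Y(\cdot,p)\quad Q_p\text{-almost surely},\qquad\int k_1\dd Q_p=\partial_pY(\cdot,p);
\end{equation}
the second identity expresses that the marginal is Lebesgue measure. Conversely, each pair $(Y,Q)$ with \eqref{eq:pair} defines a stationary flow. It depends continuously on the pair, for locally uniform convergence of $Y$ and weak convergence of $\dd Q_p\dd p$, locally in $p$. If each $Q_p$ is a Dirac measure at $k(\cdot,p)$, then mollifying $Y$ and $k$ in both variables preserves \eqref{eq:pair} and yields the flows of coefficient fields, namely $c(\xi,Y(\xi,p))=(1,k_2,k_3)/k_1$. So it suffices to approximate by such Dirac pairs.

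Mollification in $\xi$ preserves \eqref{eq:pair}. So does the substitution $k\mapsto(1-\delta)k+\delta k^0$, $Y\mapsto(1-\delta)Y+\delta(k^0_1p+k^0_2\xi)$, with $k^0$ interior to $K^*$. We may therefore assume that the profiles lie in a compact subset of $C^\infty(\R;K')$, with $K'$ compact, convex and interior to $K^*$, and that $\partial_\xi Y$ is Lipschitz.

Divide the $p$-axis into intervals of length $1/n$. On each, approximate the average of the $Q_p$ by a measure on finitely many of the profiles occurring there, and assign these profiles to subintervals of proportional lengths. This gives $k^n(\xi,p)$ whose Dirac measures converge to $\dd Q_p\dd p$, with $k_2^n\to\partial_\xi Y$ uniformly. By \eqref{eq:pair}, $E_n\coloneqq\int_0^p(k_1^n-\partial_pY)\dd p'$ and $\partial_\xi E_n$ tend to $0$ locally uniformly. Take cut-offs $0\leq\zeta_n\leq1$ with $|\nabla\zeta_n|\leq1$ that exhaust $\R^2$ so slowly that these convergences are uniform on $\spt\zeta_n$. With $\bar k\coloneqq\int k\dd Q_p$ put
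\[
 Y_n\coloneqq Y+\zeta_nE_n,\qquad\tilde k^n\coloneqq\big(\partial_pY_n,\ \partial_\xi Y_n,\ \zeta_nk_3^n+(1-\zeta_n)\bar k_3\big).
\]
Then $\tilde k^n$ differs from $\zeta_nk^n+(1-\zeta_n)\bar k\in K'$ by a term tending to $0$ uniformly. For large $n$ it has values in $K^*$, and $(Y_n,\tilde k^n)$ are the required Dirac pairs.
\end{proof}

\begin{rem}
For $m=1$ and $a=0$, the operator $\cS_\eta$ determines $\mathsf R_\eta$. Indeed, $N_\eta$ is the Laplace transform of $P_t\coloneqq J^*\e^{-tD}J$, and for $\varphi\in C_c^\infty(\R^d)$
\[
 \lim_{t\downarrow0}\frac2{t^2}\big(\|\varphi\|^2-\Re\langle\varphi,P_t\varphi\rangle\big)=\|DJ\varphi\|^2=\int\langle\nabla\varphi,\mathsf R_\eta\nabla\varphi\rangle\dd x .
\]
Rapidly oscillating $\varphi$ recover the symmetric matrix $\mathsf R_\eta$. For \eqref{eq:boltz} it equals $I/d$. So in the plane \eqref{eq:boltz} is not a $G$-limit, whatever bound is imposed on the velocities, and Theorem \ref{thm:intro1} fails for $d=2$.
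\end{rem}

\section{Conclusion}\label{sec:concl}

For $d\geq3$, the equations \eqref{eq:eff} form the smallest class that contains the transport equations \eqref{eq:transport} and is closed under $G$-convergence. Their memory and their spatial nonlocality are restricted only by stationarity, incompressibility and the range of the coefficients. In the plane the velocities at each point must also be collinear. We have shown this to be sufficient only when $K$ excludes stagnation. Otherwise streamlines can close up, and we do not know the answer.

\begin{problem}
Determine the $G$-closure for $d=2$ when $0$ is an admissible velocity.
\end{problem}

\end{document}
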